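\documentclass[onecolumn,pra]{revtex4}
\usepackage{amsmath,amssymb,dsfont}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb E}
\newcommand{\Cp}{C_{\mathrm p}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Exact Onset of Replica Symmetry Breaking in Multimode Cavities and Quantum Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the disordered Dicke model of $N$ atoms and $M=\alpha N$ degenerate modes, and we determine its spin-glass transition exactly, for every detuning, photon frequency, ratio $\alpha$ and positive temperature. The critical coupling is fixed by $(1+\sqrt\alpha)J\chi=1$, where $\chi$ is the susceptibility of a self-consistent single atom. Below it we compute the free energy and prove that the overlap vanishes. Above it we prove that Replica Symmetry is broken at every coupling. The same proof locates the transition of the Sherrington-Kirkpatrick model in a transverse field at $J\chi=1$. Neither the replica trick nor the static approximation is used.
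\end{abstract}
\maketitle

\section{Introduction}

In Parisi's solution of the Sherrington-Kirkpatrick (SK) model~\cite{SK,Parisi}, the overlap between two copies of a sample keeps fluctuating in the thermodynamic limit. For classical spins this phenomenon, Replica Symmetry Breaking (RSB), is now under mathematical control~\cite{Talagrand,Panchenko}.

Much less is known in a transverse field $h$. The replica method predicts that the paramagnet becomes unstable when its local susceptibility reaches the inverse coupling $1/J$~\cite{BrayMoore,MillerHuse}. On the rigorous side there are variational formulas for the free energy~\cite{QParisi}. The model is known to be paramagnetic for $\beta J<1$~\cite{LRRS} and for $h>4J\tanh\beta h$~\cite{MWhigh}, and to have a non-zero overlap at low temperature and weak field~\cite{LMRW}. Manai and Warzel located the transition in a modified model, where a counterterm removes the self-interaction of the spins, and left open that of the original model~\cite{MWline}.

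Atoms in multimode cavities were proposed as a realization of such systems in Refs.~\cite{GLG,Strack}, and overlap distributions have since been measured in driven cavities~\cite{Lev}. The underlying Dicke model is solvable for a finite number $M$ of modes~\cite{HeppLieb,RCV}. For $M\propto N$ and $h=0$ it reduces to the Hopfield model~\cite{AGS}, whose free energy has recently been obtained~\cite{CCM,Ali}. For Gaussian patterns, Ref.~\cite{CCM} also finds RSB in the whole glass phase. For $h\neq0$ there are replica calculations~\cite{Strack,Nishimori}. Rotondo, Tesio and Caracciolo~\cite{RTC} related the many-mode Dicke model to the SK model at zero field and at very strong field, where the glass phase is out of reach. They suggested that the connection, and with it RSB, should extend to intermediate fields.

Here we treat all fields. We prove that the Dicke model with Gaussian couplings has a single threshold separating a paramagnet from an RSB phase. We characterize this threshold exactly and solve the model on the paramagnetic side. We then prove the same statements for the transverse-field SK model. The main step is to exclude a discontinuous transition that would preempt the instability of the paramagnet. We do so by means of a ferromagnetic correlation inequality along the imaginary-time direction.

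\section{Model and critical coupling}
\label{sec:model}

We consider the Hamiltonian of Refs.~\cite{GLG,Strack,RTC}, with degenerate modes and no longitudinal field:
\begin{equation}
H=h\sum_{i=1}^N\sigma_i^z+\omega\sum_{\ell=1}^Ma_\ell^\dagger a_\ell+\sqrt{\frac{J\omega}{2}}\sum_{\ell,i}G_{\ell i}(a_\ell^\dagger+a_\ell)\sigma_i^x .
\label{eq:H}
\end{equation}
The $G_{\ell i}$ are independent centered Gaussians of variance $1/N$, and $\E$ denotes their average. We fix $h\ge0$ and $\beta,\omega,J>0$, and let $M/N\to\alpha\in(0,\infty)$.

Expanding in the eigenbasis of the $\sigma_i^x$ and integrating out the photons gives $\Tr e^{-\beta H}=(1-e^{-\beta\omega})^{-M}(2\cosh\beta h)^N\mathcal Z$, with
\begin{equation}
\mathcal Z=\int\prod_i\mu(d\sigma_i)\,e^{S(\sigma)},\qquad S(\sigma)=\frac12\sum_{i,j}W_{ij}(\sigma_i,D\sigma_j),\qquad W=G^TG .
\label{eq:Z}
\end{equation}
Here $\sigma_i(\tau)=\pm1$ is a $\beta$-periodic path, and the probability measure $\mu$ gives weight $h\,d\tau$ to each flip. The photon propagator is
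\begin{equation*}
D(\tau)=\frac{J\omega}{2}\frac{\cosh\omega(\beta/2-|\tau|)}{\sinh(\beta\omega/2)},\qquad \hat D(\nu)=\int_0^\beta e^{i\nu\tau}D(\tau)\,d\tau=\frac{J\omega^2}{\omega^2+\nu^2},\qquad \nu\in\frac{2\pi}{\beta}\mathbb Z .
\end{equation*}
We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm, both of paths and of kernels. Kernels multiply as integral operators, and a number used as a kernel stands for the constant kernel. Inequalities between kernels are \emph{pointwise}.

Replicas $\sigma^1,\sigma^2,\dots$ are independent samples of the Gibbs measure $\av{\cdot}$ of Eq.~\eqref{eq:Z}. Their overlaps are $Q^{ab}(\tau,\tau')=\sigma^a(\tau)\cdot\sigma^b(\tau')/N$. In particular, $R=Q^{12}(0,0)$ is the overlap found by measuring all the $\sigma_i^x$ in two copies. Its law under $\E\av{\cdot}$ is the averaged overlap distribution $P(q)$.

The solution is expressed through a single atom with a bounded even self-interaction $K(\tau-\tau')\ge0$, in a static field $b$:
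\begin{equation*}
\mu_{K,b}(d\sigma)=\exp\Big[\tfrac12(\sigma,K\sigma)+b\int_0^\beta\sigma\,d\tau-\Lambda(K,b)\Big]\mu(d\sigma).
\end{equation*}
Here $\Lambda$ normalizes the measure. We call $m_K(b)$ its magnetization and $\Gamma_{K,b}$ its connected two-point function, so that $m_K'(b)=\hat\Gamma_{K,b}(0)$. Set
\begin{equation}
c_*=\frac1{(1+\sqrt\alpha)J},\qquad \Omega(C)=-\frac\alpha2\Tr\log(\mathds 1-CD),\qquad K[C]=\alpha D(\mathds 1-CD)^{-1}.
\label{eq:defs}
\end{equation}
Let $\mathcal C$ be the set of even kernels $C(\tau-\tau')$ with $0\le C\le1$ and $\hat C(0)\le c_*$. On $\mathcal C$ the functional $\Omega$ is strictly convex, with gradient $K[C]/2$. The geometric series shows that $K[C]$ is non-negative and increases with $C$ and with $J$. Throughout we abbreviate $c=\hat C(0)$ and $k=\widehat{K[C]}(0)=\alpha J/(1-Jc)$. The self-consistency equation and its functional are
\begin{equation}
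C=\Gamma_{K[C],0},\qquad \Phi(C)=\Lambda(K[C],0)-\tfrac12(K[C],C)+\Omega(C).
\label{eq:sc}
\end{equation}

We shall prove the following three statements, for all $\alpha,\beta,\omega$ and $h$.

\emph{(i) Critical coupling.} There is a $J_c$ such that Eq.~\eqref{eq:sc} has a solution in $\mathcal C$ if and only if $J\le J_c$. For $J<J_c$ this solution $\Cp$ is unique, and its susceptibility $\chi=\hat C_{\mathrm p}(0)$ is smaller than $c_*$. Moreover
\begin{equation}
\lim_{J\uparrow J_c}(1+\sqrt\alpha)J\chi=1,\qquad \frac{h\coth\beta h}{(1+\sqrt\alpha)^2}\le J_c\le\frac{h\coth\beta h}{1+\sqrt\alpha}.
\label{eq:Jc}
\end{equation}

\emph{(ii) Paramagnet.} For $J<J_c$,
\begin{equation}
\lim_{N\to\infty}\frac1N\E\log\mathcal Z=\Phi(\Cp),\qquad\lim_{N\to\infty}\E\av{R^2}=0 .
\label{eq:para}
\end{equation}

\emph{(iii) Replica Symmetry Breaking.} For $J>J_c$,
\begin{equation}
\liminf_{N\to\infty}\Big[\E\av{R^4}-\big(\E\av{R^2}\big)^2\Big]>0 .
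\label{eq:RSB}
\end{equation}
Thus no limit of $P(q)$ is a single peak, or a pair of peaks related by spin reversal.

At $h=0$ one has $\Cp=1$ and $\chi=\beta$, which gives the Hopfield temperature $T_g=(1+\sqrt\alpha)J$. For $\alpha\to0$ both bounds in Eq.~\eqref{eq:Jc} tend to the superradiant threshold of Ref.~\cite{HeppLieb}.

\medskip\noindent\emph{A correlation inequality.}
Upon discretizing time, $\mu_{K,b}$ is a limit of finite Ising ferromagnets. The Griffiths and Griffiths-Hurst-Sherman (GHS) inequalities~\cite{GHS} therefore give $0\le\Gamma_{K,b}=\Gamma_{K,-b}\le\Gamma_{K,0}$, and show that $\Gamma_{K,0}$ increases with $K$. We also need
\begin{equation}
\Gamma_{K,b}\le\Gamma_{K',0}+\Gamma_{K',0}\,(K-K')_+\,\Gamma_{K,b}\qquad(K,K'\ge0).
\label{eq:SL}
\end{equation}
This is an inequality of Simon-Lieb type~\cite{SimonLieb}; see Ref.~\cite{Panis} for a related one in a field. We derive it with random currents. By monotonicity we may replace $K'$ by $\min(K,K')$. It then suffices to treat a finite ferromagnet made of primed bonds and of additional bonds $\Delta_{uv}\ge0$.

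First let $b=0$. Let $T$ and $T'$ be the two-point functions with and without the additional bonds. Take a current $n$ on all bonds and a current $n'$ on the primed ones, with the usual weights divided by the two partition functions. Write $x\sim u$ if $x$ and $u$ are joined by primed bonds on which $n+n'>0$. The switching lemma~\cite{GHS,ADS} states that a pair of sources $\{x,u\}$ can be moved from $n'$ to $n$, at the price of the indicator of $x\sim u$. Hence $T_{xy}-T'_{xy}$ is the weight of the pairs with $\partial n=\{x,y\}$, $\partial n'=\emptyset$ and $x\not\sim y$.

For such a pair, parity forces $n_{uv}\ge1$ on some additional bond with $x\sim u$. Lowering $n_{uv}$ by one costs at most a factor $\Delta_{uv}$ and creates sources at $u$ and $v$. Moving $\{x,u\}$ to $n'$ gives $T_{xy}-T'_{xy}\le\sum_{u,v}T'_{xu}\Delta_{uv}T_{vy}$.

For $b>0$, represent the field by a ghost site. The connected function is the weight of two currents of the full model, with sources $\{x,y\}$ and $\emptyset$, in which $x$ is not joined to the ghost. Conditioning on the ghost cluster writes it as an average of $T^V_{xy}$~\cite{AF}. Here $V$ is the complement of the ghost cluster of two sourceless currents, so its law does not depend on $x,y$. The matrix $T^V$ is the zero-field two-point function of the subgraph $V$, extended by zero. The zero-field bound in $V$ and Griffiths' inequality give $T^V\le T'+T'\Delta T^V$. Averaging over $V$ proves Eq.~\eqref{eq:SL}.

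\medskip\noindent\emph{Comparison principle.}
Let $\Cp\in\mathcal C$ solve Eq.~\eqref{eq:sc} with $\chi<c_*$. For any random static field $b$ we claim that
\begin{equation}
C\in\mathcal C,\quad C=\E_b\Gamma_{K[C],b}\quad\Longrightarrow\quad C\le\Cp .
\label{eq:comp}
\end{equation}
Indeed, Eq.~\eqref{eq:SL} gives $(C-\Cp)_+\le\Cp(K[C]-K[\Cp])_+C$, while $K[C]-K[\Cp]=\alpha^{-1}K[C](C-\Cp)K[\Cp]$. Integrating over time,
\begin{equation*}
\int(C-\Cp)_+\le\theta(\chi)\theta(c)\int(C-\Cp)_+,\qquad\theta(c)=\frac{\sqrt\alpha Jc}{1-Jc}.
\end{equation*}
Since $\theta$ is increasing and $\theta(c_*)=1$, the integral vanishes.

\medskip\noindent\emph{Proof of (i).}
Let $J_c$ be the supremum of the couplings for which a solution in $\mathcal C$ exists. Iterate the increasing map $C\mapsto\Gamma_{K[C],0}$ from $C=0$. For $J<J_c$ the iterates stay below a solution at a larger coupling, so they converge to a solution with $\chi<c_*$. It is unique by Eq.~\eqref{eq:comp}, applied in both directions. It increases with $J$, and its limit solves Eq.~\eqref{eq:sc} at $J_c$.

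By Eq.~\eqref{eq:SL}, adding to $K$ a non-negative kernel of integral $\delta<1/\chi$ raises a susceptibility $\chi$ to at most $\chi/(1-\chi\delta)$. Suppose that $\chi<c_*$ at $J_c$. A kernel $C\ge\Cp$ with $c\le\chi+r$ is then mapped to one with susceptibility at most $\chi+\theta(\chi)^2r+o(r)$. This is less than $\chi+r$ for small $r$, and remains so for $J$ slightly above $J_c$. The iteration from $\Cp$ would then give a solution in $\mathcal C$ above $J_c$, which is impossible.

Finally, let $\chi_0=\tanh(\beta h)/h$ be the susceptibility of $\mu$. A solution requires $\chi_0\le c_*$. Conversely, the map preserves $\mathcal C$ if $1/\chi_0\ge1/c_*+k|_{c=c_*}=(1+\sqrt\alpha)^2J$. This proves Eq.~\eqref{eq:Jc}.

\section{Coupled replicas and pure states}
\label{sec:state}

To apply the comparison principle to the $N$-atom system we need a state whose connected autocorrelation belongs to $\mathcal C$. We now show that such a state exists at every coupling.

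We use two standard facts. First, $\|G\|_\op$ exceeds $1+\sqrt\alpha+\epsilon$ with probability $e^{-\Theta(N\epsilon^2)}$ at most, and we discard this event when convenient. Second, on the convex set where $\|G\|_\op$ is bounded, $\log\mathcal Z$ is an $O(\sqrt N)$-Lipschitz function of $\sqrt NG$. Together with $0\le S\le\beta JN\|G\|_\op^2/2$, Gaussian concentration then gives, for small fixed $\epsilon$ and large $N$,
\begin{equation}
\mathbb P\big(|\log\mathcal Z-\E\log\mathcal Z|>N\epsilon\big)\le e^{-\mathrm{const}\,N\epsilon^2}.
\label{eq:conc}
\end{equation}

\medskip\noindent\emph{Limiting overlaps.}
Let $\Xi_\nu=\int_0^\beta e^{i\nu\tau}\av{\sigma(\tau)\sigma(0)^T}d\tau$. For a unit vector $u$ and $A=\sum_iu_i\sigma_i^x$, the spectral representation gives
\begin{equation*}
0\le u\cdot\Xi_\nu u\le\av{[A,[H,A]]}/\nu^2\le4h/\nu^2\qquad(\nu\ne0).
\end{equation*}
Also $\sum_\nu\Tr\Xi_\nu=\beta N$. If $R_{ab}$ is the average of $Q^{ab}$ over both times, it follows that
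\begin{equation}
\av{\|Q^{12}-R_{12}\|^2}=N^{-2}\sum_{(\nu,\nu')\ne(0,0)}\Tr\Xi_\nu\Xi_{\nu'}=O(1/N).
\label{eq:static}
\end{equation}
The two replicas can be shifted independently in time, so the same bound holds at any fixed pair of times. In particular $R-R_{12}\to0$.

The total number $n_f$ of flips obeys $\av{e^{n_f}}\le e^{(e-1)\beta hN}$, because this tilt amounts to $h\to eh$ in $H$. Thus $n_f=O(N)$ with high probability, and a time shift by $s$ changes $Q^{11}$ by $O(\sqrt s)$ in norm. By the Kolmogorov-Riesz criterion, $Q^{11}$ then lies in a fixed compact subset of $L^2$. The same holds for the kernels $\sigma^a(\tau)\cdot W\sigma^b(\tau')/N$. From any sequence of sizes we can therefore extract a subsequence along which all these overlaps converge in law. We work along such a subsequence.

The Dovbysh-Sudakov theorem~\cite{Panchenko} states that an infinite positive semidefinite array with permutation-invariant law has the form $v_a\cdot v_b+d_a\delta_{ab}$. The $v_a$ lie in a Hilbert space, and the pairs $(v_a,d_a)$ are independent samples of a random measure. We apply it to $R_{ab}$, with the diagonal replaced by $1+\iota(Q^{aa})$, where $\iota$ is a Borel injection into $[0,1]$. In the limit we obtain $Q^{ab}=v_a\cdot v_b$ for $a\ne b$, with the $(v_a,Q^{aa})$ conditionally independent and identically distributed.

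Let $\mathcal S$ be the support of the law of $(Q^{11},|v_1|^2)$, which is compact. Further samples fall arbitrarily close to the first one with positive probability. Hence, for $(Q,q)\in\mathcal S$ and $C=Q-q$, every event
\begin{equation}
\mathcal A_{n,\delta}=\big\{\|Q^{ab}-q-\delta_{ab}C\|<\delta\ \text{ for all }a,b\le n\big\}
\label{eq:An}
\end{equation}
has probability bounded away from zero as $N\to\infty$. We claim that
\begin{equation}
\text{there are points }(Q,q)\in\mathcal S\text{ with }C=Q-q\in\mathcal C\text{ and }q\text{ arbitrarily close to }\max_{\mathcal S}q .
\label{eq:good}
\end{equation}

\medskip\noindent\emph{Time-translation invariance and positivity.}
Let $\omega_1,\omega_2,\dots$ enumerate the positive rationals, and put $B_j(\tau)=2^{-j}\cosh\omega_j(\beta/2-|\tau|)/\cosh(\beta\omega_j/2)$. By uniqueness of Laplace transforms, an even periodic function orthogonal to all the $B_j$ vanishes. Define
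\begin{equation*}
L(Q,q)=\lambda_0q+\sum_{j\ge1}\lambda_j(B_j,Q),\qquad p(\lambda)=\max_{\mathcal S}L,
\end{equation*}
with $\lambda_j\in[1,2]$ for $j\ge1$ and $\lambda_0$ large. A maximizer has $q\ge\max_{\mathcal S}q-4\beta^2/\lambda_0$. Since $p$ is convex, by Fubini's theorem we can choose $\lambda$ so that all its partial derivatives exist. All maximizers then share the values of $q$ and of every $(B_j,Q)$.

We select the maximizers by tilting two replicas with $e^{tY}$, where
\begin{equation*}
Y=\frac{2\lambda_0}\beta\int_0^\beta Q^{12}(\tau,\tau)\,d\tau+\sum_{a=1,2}\sum_j\lambda_j(B_j,Q^{aa})\ \longrightarrow\ \sum_{a=1,2}L(Q^{aa},|v_a|^2)-\lambda_0|v_1-v_2|^2 .
\end{equation*}
We always let $N\to\infty$ first and $t\to\infty$ afterwards, so that $t^{-1}\log\E\av{e^{tY}}\to2p(\lambda)$.

This tilt comes from a self-adjoint Hamiltonian $H_2$. Its first term is a ferromagnetic coupling between two copies of $H$. Each $B_j$ is generated by attaching to every atom its own oscillator of frequency $\omega_j$. The sum over $j$ converges uniformly and can be truncated first.

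Multiply the couplings to the oscillators of one type $j$ by a step function $f(\tau)$, equal to $f_l$ on an interval of length $\tau_l$. This replaces $B_j$ by $f(\tau)B_j(\tau-\tau')f(\tau')$. As in chessboard estimates~\cite{FILS}, H\"older's inequality gives
\begin{equation*}
\Big|\Tr\prod_le^{-\tau_lH_2(f_l)}\Big|\le\prod_l\big(\Tr e^{-\beta H_2(f_l)}\big)^{\tau_l/\beta}.
\end{equation*}
Divide by the untilted trace, average over the disorder using H\"older's inequality again, and take the two limits. For every maximizer $(Q,q)$ we get
\begin{equation*}
p(\lambda)+\lambda_j\iint[f(\tau)f(\tau')-1]\,B_j(\tau-\tau')Q(\tau,\tau')\,d\tau\,d\tau'\le\frac1\beta\int_0^\beta p\big(\dots,\lambda_jf(\tau)^2,\dots\big)\,d\tau .
\end{equation*}
Take $f=1+\epsilon f_1$ with $\int f_1=0$. The right side is $p(\lambda)+o(\epsilon)$, and $\epsilon$ can have either sign. Hence $\int B_j(s)Q(\tau,\tau+s)\,ds$ does not depend on $\tau$.

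For $\nu\ne0$, the function $a_\nu(s)=\int e^{-i\nu\tau}Q(\tau,\tau+s)\,d\tau$ is therefore odd. The symmetry of $Q$ also gives $a_\nu(-s)=e^{-i\nu s}a_\nu(s)$, so $a_\nu=0$ almost everywhere. Thus $Q$ is translation invariant. It is then determined by the numbers $(B_j,Q)$, and the maximizer is unique. Consequently the tilted law concentrates on
\begin{equation}
Q^{11}=Q^{22}=Q,\qquad Q^{12}=q,\qquad v_1=v_2 .
\label{eq:tilt}
\end{equation}

For any self-adjoint $A$ one has $\Tr[e^{-(\beta-\tau)H_2}Ae^{-\tau H_2}A]\ge0$. Let $A$ be the difference of the operators $\sigma^x_i$ of the two copies, and sum over $i$. The tilted mean of $Q^{11}+Q^{22}-Q^{12}-Q^{21}$ is then non-negative. Therefore $0\le C\le1$.

\medskip\noindent\emph{Stability.}
It remains to prove $c\le c_*$, the analogue of Plefka's condition~\cite{Plefka}. For a matrix $\varphi$ write $P^{ab}[\varphi](\tau,\tau')=\sigma^a(\tau)\cdot\varphi\sigma^b(\tau')/N$. Take $\varphi=(\mathds 1-\kappa W)^{-1}$ with $0\le\kappa<(1+\sqrt\alpha)^{-2}$. Let $\psi$ be a bounded function of $\sigma^1,\sigma^2$. It may also depend smoothly on finitely many Fourier coefficients of the kernels $P[W]$ of these two replicas. Gaussian integration by parts gives, for $a,b\in\{1,2\}$,
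\begin{equation}
\E\av{\psi P^{ab}[W\varphi]}=\E\Big\langle\psi\Big(r_\kappa P^{ab}[\varphi]+\sum_{d=1,2}Q^{ad}DP^{db}[W\varphi]-2Q^{a3}DP^{3b}[W\varphi]\Big)\Big\rangle+o(1),
\label{eq:IBP}
\end{equation}
where $r_\kappa=\alpha+\lim N^{-1}\kappa\Tr W\varphi$.

To see this, write $NP^{ab}[W\varphi]=\sum_{\ell,i}G_{\ell i}\sigma^a_i(G\varphi\sigma^b)_\ell$ and use
\begin{equation*}
\frac{\partial S}{\partial G_{\ell i}}=(\sigma_i,D(G\sigma)_\ell),\qquad\sum_\ell\frac{\partial(G\varphi x)_\ell}{\partial G_{\ell i}}=(M+\kappa\Tr W\varphi)(\varphi x)_i+\kappa(\varphi W\varphi x)_i .
\end{equation*}
The last term and the derivative of $\psi$ contribute $O(1/N)$. A Lipschitz cutoff on $\|G\|_\op$ keeps $\varphi$ bounded, with an exponentially small error. By the Marchenko-Pastur law, $r_\kappa\to\alpha+\sqrt\alpha$ as $\kappa\uparrow(1+\sqrt\alpha)^{-2}$.

Now choose $\psi=e^{tY}/\E\av{e^{tY}}$, and let $u$ be the time average of $\sigma^1-\sigma^2$. By Eq.~\eqref{eq:tilt}, $u\cdot\sigma^d(\tau)/N$ tends to $c/\beta$, $-c/\beta$ and $0$ for $d=1,2,3$. Let $\gamma$ and $\gamma'\ge0$ be limit points of the tilted means of $u\cdot\varphi u/N$ and $u\cdot W\varphi u/N$. Equation~\eqref{eq:IBP} and the identity $\varphi=\mathds 1+\kappa W\varphi$ give
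\begin{equation*}
(1-Jc)\gamma'=r_\kappa\gamma,\qquad\gamma=2c/\beta+\kappa\gamma' .
\end{equation*}
If $c>0$, these imply $1-Jc\ge\kappa r_\kappa$. At the endpoint of the range of $\kappa$ this reads $1-Jc\ge\sqrt\alpha/(1+\sqrt\alpha)$, that is, $c\le c_*$. This proves Eq.~\eqref{eq:good}.

\section{Paramagnetic regime and free energy}
\label{sec:para}

We now prove (ii). The annealed bound is of no use here: $\E\mathcal Z$ is infinite for $\beta J>1$, whereas for $h>0$ the paramagnet extends to arbitrarily low temperature.

\medskip\noindent\emph{Lower bound.}
We use a second moment with constrained self-overlap, as Ref.~\cite{MWline} does around the free atom. Put $K=K[\Cp]$ and $B=K/\alpha$, so that $B^{-1}=D^{-1}-\Cp$. Write $e^S$ as the mean of $e^X$, with $X=\sum_{\ell,i}G_{\ell i}(\sigma_i,x_\ell)$, over independent Gaussian photon paths $x_\ell$ of covariance $D$. If $\tilde Q^{ab}=M^{-1}\sum_\ell x^a_\ell\otimes x^b_\ell$, then $\E X^aX^b=M(Q^{ab},\tilde Q^{ab})$.

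Change the law of each atom to $\mu_{K,0}$ and the covariance of each photon to $B$. The old measure has density
\begin{equation*}
\exp\Big[N\Lambda(K,0)-\tfrac N2(K,Q^{11})+\tfrac M\alpha\Omega(\Cp)-\tfrac M2(\Cp,\tilde Q^{11})\Big]
\end{equation*}
with respect to the new one. Let $\mathcal R$ be the set where $Q^{11}$ and $\tilde Q^{11}$ are within $\delta$ of $\Cp$ and $B$ in trace norm. Its new measure tends to one by the law of large numbers. With integrals taken in the new measure,
\begin{equation*}
\mathcal Z\ge e^{N[\Phi(\Cp)-O(\delta)]}\,\mathcal Y,\qquad\mathcal Y=\int_{\mathcal R}e^{X-\E X^2/2},\qquad\E\mathcal Y\to1,\qquad\E\mathcal Y^2=\iint_{\mathcal R\times\mathcal R}e^{M(Q^{12},\tilde Q^{12})} .
\end{equation*}
Since $\sqrt\alpha\,\chi\|B\|_\op=\theta(\chi)<1$, there is a $\vartheta<1$ such that, for large $N$,
\begin{equation}
M(Q^{12},\tilde Q^{12})\le\frac{\vartheta N\|Q^{12}\|^2}{2\chi^2}+\frac{\vartheta M\|\tilde Q^{12}\|^2}{2\|B\|_\op^2}.
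\label{eq:split}
\end{equation}

The Griffiths and GHS inequalities give $\int e^{(f,\sigma)}d\mu_{K,0}\le e^{(|f|,\Cp|f|)/2}\le e^{\chi\|f\|^2/2}$. Let $\Pi$ project on the $d$ lowest real Fourier modes. Given $\sigma^2$ in $\mathcal R$, the matrix $\sqrt N\,\Pi Q^{12}\Pi$ is then sub-Gaussian in $\sigma^1$, with variance at most $\chi\|Q^{22}\|_\op\le\chi(\chi+\delta)$ in every direction. Linearizing the square by a Gaussian integral, we find for small $\delta$
\begin{equation*}
\int\exp\Big[\frac{\vartheta N\|\Pi Q^{12}\Pi\|^2}{2\chi^2}\Big]\prod_i\mu_{K,0}(d\sigma_i^1)\le\big[1-\vartheta(1+\delta/\chi)\big]^{-d^2/2}.
\end{equation*}
On $\mathcal R\times\mathcal R$ the rest of $\|Q^{12}\|^2$ is at most $2\beta[\Tr(\mathds 1-\Pi)\Cp+\delta]$, by the Cauchy-Schwarz inequality. The photon term of Eq.~\eqref{eq:split} is treated in the same way, with $\|B\|_\op$ in place of $\chi$.

Taking $d$ large and $\delta$ small, we get $\E\mathcal Y^2\le e^{\epsilon N}$ for any given $\epsilon>0$. By the Paley-Zygmund inequality, $\mathcal Y\ge1/3$ with probability at least $e^{-\epsilon N}/5$. Comparison with Eq.~\eqref{eq:conc} gives
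\begin{equation}
\liminf_{N\to\infty}N^{-1}\E\log\mathcal Z\ge\Phi(\Cp).
\label{eq:lower}
\end{equation}

\medskip\noindent\emph{Energy of a magnetization profile.}
Let $z$ be a standard Gaussian. Let $\mathcal M$ be the set of odd nondecreasing functions $\rho:\mathbb R\to[-1,1]$, which is compact in the norm $(\E\rho(z)^2)^{1/2}$. The profile of a vector $m\in[-1,1]^N$ is the $\rho_m\in\mathcal M$ for which $|\rho_m(z)|$ has the empirical law of the $|m_i|$. We set
\begin{equation}
q(\rho)=\E\rho(z)^2,\qquad a(\rho)=\E z\rho(z)\le\sqrt{q(\rho)},\qquad e(\rho)=\big(\sqrt{\alpha q(\rho)}+a(\rho)\big)^2 .
\label{eq:e}
\end{equation}
For each $\rho\ne0$ there is an $\eta>0$ such that, with probability tending to one,
\begin{equation}
m\cdot Wm/N\le e(\rho)-\eta\qquad\text{whenever }\|\rho_m-\rho\|<\eta .
\label{eq:strict}
\end{equation}
By compactness, $m\cdot Wm/N\le e(\rho_m)+o(1)$ then holds uniformly in $m$. The strict gap will be needed in Sec.~\ref{sec:RSB}.

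To prove Eq.~\eqref{eq:strict} we use Gaussian comparison with exponential moments, following Gordon and Stojnic~\cite{Gordon}. As $\|G\|_\op$ is bounded, it suffices to let $m$ range over the signed permutations of the vector $(\rho(z_i))_i$, where the $z_i$ are Gaussian quantiles. For unit vectors $u\in\mathbb R^M$, compare the processes
\begin{equation*}
\sqrt N\,u\cdot Gm+|m|z\qquad\text{and}\qquad|m|\,u\cdot g+g'\cdot m,
\end{equation*}
where $g,g'$ are independent standard Gaussian vectors. The variances agree. The first covariance exceeds the second by $(1-u\cdot u')(|m|^2-m\cdot m')\ge0$. Slepian's inequality gives, for $t>0$,
\begin{equation*}
e^{t^2|m|^2/2}\,\E e^{t\sqrt N\max|Gm|}\le\E e^{t|m||g|}\;\E e^{t\max g'\cdot m}.
\end{equation*}
We bound $|g|\le(|g|^2+M)/(2\sqrt M)$. We also use Young's inequality $g_i'm_i\le V(g_i')+V^*(m_i)$, where $V(x)=\int_0^x\rho$ and its Legendre transform obeys $V^*(\rho(z))=z\rho(z)-V(z)$. Both expectations then factorize, and
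\begin{equation*}
\limsup_{N\to\infty}\frac1N\log\E e^{t\sqrt N\max|Gm|}\le t\sqrt{e(\rho)}+\frac{t^2}2\Big[\Var V(z)-\frac{q(\rho)}2\Big]+O(t^3).
\end{equation*}
Since $V$ is even, its Hermite expansion gives $\Var V\le\E V'^2/2=q(\rho)/2$, with equality only for quadratic $V$. Equality is excluded because $\rho$ is bounded and non-zero. Markov's inequality at small $t$ proves Eq.~\eqref{eq:strict}.

\medskip\noindent\emph{Upper bound.}
Let $I_K(x)=\sup_b[\beta bx-\Lambda(K,b)+\Lambda(K,0)]$. This function is even and convex. It is bounded on $[-1,1]$, because constant paths have positive probability. We introduce a functional of Thouless-Anderson-Palmer type~\cite{TAP}:
\begin{equation}
\mathcal T(C,\rho)=\Phi(C)+\frac\beta2\big[Je(\rho)-kq(\rho)\big]-\E I_{K[C]}(\rho(z)).
\label{eq:T}
\end{equation}
For any point $(Q,q)$ given by Eq.~\eqref{eq:good}, we claim that along our subsequence
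\begin{equation}
\limsup N^{-1}\E\log\mathcal Z\le\max\{\mathcal T(C,\rho):\rho\in\mathcal M,\ q(\rho)=q\}.
\label{eq:upper}
\end{equation}

We use Subag's device of sampling many replicas from one state~\cite{Subag}. The event~\eqref{eq:An} has positive limiting probability. By Eq.~\eqref{eq:conc}, it is therefore enough to bound the first moment of $\mathcal Z^n\av{1_{\mathcal A_{n,\delta}}}$ on the event where $m\cdot Wm/N\le e(\rho_m)+o(1)$ for all $m$.

Let $m$ be the average of $\sigma^1,\dots,\sigma^n$ over replicas and time. Since constants are eigenfunctions of $D$,
\begin{equation*}
\sum_aS(\sigma^a)=\frac{n\beta J}2\,m\cdot Wm+\sum_aS(\sigma^a-m).
\end{equation*}
We bound the first term through $e(\rho_m)$ and average the exponential of the second over $G$. This gives $\det(\mathds 1-\mathbb QD)^{-M/2}$, where $\mathbb Q$ is the overlap operator of the paths $\sigma^a-m$ on $L^2\otimes\mathbb R^n$.

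On $\mathcal A_{n,\delta}$, up to $O(n\delta)$, the operator $\mathbb Q$ is $C\otimes\mathds 1$ with its constant eigenvector projected out. Here $C$ is positive semidefinite, $D$ is trace class and $Jc<1$. The determinant factor is thus at most $e^{nN[\Omega(C)+O_n(\delta)]}$. On the same event $q(\rho_m)=q+c/(n\beta)+O(\delta)$. Replacing $\mu$ by $\mu_{K,0}$, with $K=K[C]$, produces the factor
\begin{equation*}
\exp\big\{nN\big[\Lambda(K,0)-\tfrac12(K,C)-\tfrac12\beta kq+O(\delta)\big]\big\}.
\end{equation*}
Under the new measure the $m_i$ are independent. Chernoff's bound shows that $I_K(m_i)\ge x$ has probability at most $2e^{-nx}$, so the mean of $\exp[n\sum_iI_K(m_i)]$ is at most $(1+2n\max I_K)^N$. We multiply and divide by this exponential, and bound the remaining function of $\rho_m$ by its supremum. Letting $N\to\infty$, $\delta\to0$ and $n\to\infty$, in this order, proves Eq.~\eqref{eq:upper}.

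\medskip\noindent\emph{Solution of the variational problem.}
We show that, for $J<J_c$, the only maximizer of $\mathcal T$ on $\mathcal C\times\mathcal M$ is $(\Cp,0)$. A maximizer $(C,\rho)$ exists, because $\mathcal C$ is weakly compact and $\mathcal T$ is upper semicontinuous. Indeed $\Lambda(K,0)-I_K(x)$ is an infimum of continuous functions. We write $K=K[C]$, $q=q(\rho)$ and $a=a(\rho)$.

Rearrangement does not decrease $\mathcal T$, so $\rho$ is also a maximizer among all measurable functions with values in $[-1,1]$. If $q>0$, its first-order condition reads
\begin{equation}
\rho(z)=m_K(b),\qquad b=yz+w\rho(z),\qquad y=J(\sqrt{\alpha q}+a),\qquad w=y\sqrt{\alpha/q}-k .
\label{eq:EL}
\end{equation}
If $q=0$ we put $b=0$. Let $\bar C=\E\Gamma_{K,b}$, and let $\bar c$ be its integral. Joint convexity of $\Lambda$ in $(K,b)$ gives, for $C'\in\mathcal C$,
\begin{equation}
\mathcal T(C',\rho)-\mathcal T(C,\rho)\ge\mathcal L(C')-\mathcal L(C),\qquad\mathcal L(C')=\Omega(C')+\tfrac12(K[C'],\bar C-C').
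\label{eq:ascent}
\end{equation}
The derivative of $\mathcal L$ at $C$ in the direction $\bar C-C$ is the second derivative of $\Omega$ in that direction. It is positive unless $\bar C=C$. Hence $C=\bar C$ whenever a small step towards $\bar C$ stays in $\mathcal C$.

We first exclude $c=c_*$. In that case $k=J(\alpha+\sqrt\alpha)$, and $2a\sqrt q\le a^2+q$ gives $Je-kq\le a^2/c_*$. Write $a^2/c_*=\max_x(2xa-c_*x^2)$ and use the definition of $I_K$. This bounds $\max\mathcal T$ by the maximum of
\begin{equation*}
\mathcal W(C,x)=\E\Lambda(K[C],xz)-\tfrac12\beta c_*x^2-\tfrac12(K[C],C)+\Omega(C)
\end{equation*}
over $x\ge0$ and over the face $c=c_*$ of $\mathcal C$. Consider a maximizer of $\mathcal W$, and define $\bar C$ with $b=xz$. Since $\partial\mathcal W/\partial(x^2)=\beta(\bar c-c_*)/2$, there are two possibilities.
\begin{itemize}
\item If $\bar c=c_*$, then $\bar C$ lies on the same face. As $k$ is constant there, Eq.~\eqref{eq:ascent} also holds for $\mathcal W$ on the face, and so $C=\bar C$. Equation~\eqref{eq:comp} gives $c\le\chi<c_*$, a contradiction.
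\item If $\bar c<c_*$, then $x=0$ and $\mathcal W(C,0)=\mathcal T(C,0)$. A step towards $\bar C$ strictly increases $\mathcal T$. Thus $\max\mathcal W<\max\mathcal T$, again a contradiction.
\end{itemize}

The maximizer of $\mathcal T$ therefore has $c<c_*$, and hence $C=\bar C$. By Eq.~\eqref{eq:comp}, $C\le\Cp$. It follows that $0\le m_K'\le\chi$, and that $c=\E m_K'(b)$.

Suppose that $q>0$. Substitution in Eq.~\eqref{eq:EL} gives
\begin{equation}
y\le\sqrt q/c_*,\qquad w\le1/c_*,\qquad a-yc=w\,c'\sqrt q,\qquad c'=\frac{1-Jc}{J\sqrt\alpha}\ge c_* .
\label{eq:three}
\end{equation}
Since $wm_K'<1$, the profile is smooth, with $\rho'=m_K'(b)(y+w\rho')\ge0$. Averaging and using $a=\E\rho'$, we get $a-yc=w\,\E[m_K'(b)\rho']$. But $\E[m_K'(b)\rho']\le\chi a<c'\sqrt q$, so Eq.~\eqref{eq:three} forces $w=0$. Then
\begin{equation*}
q=\E m_K(yz)^2\le\chi^2y^2<q,
\end{equation*}
which is impossible. Thus $\rho=0$, the kernel $C$ solves Eq.~\eqref{eq:sc}, and $C=\Cp$.

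Since $\mathcal T(\Cp,0)=\Phi(\Cp)$, Eqs.~\eqref{eq:lower} and~\eqref{eq:upper} give the free energy. They also force $q=0$ for every point in Eq.~\eqref{eq:good}, so $v_a=0$ almost surely. The subsequence was arbitrary, and (ii) is proved.

\section{Strong-coupling regime and RSB}
\label{sec:RSB}

Suppose that Eq.~\eqref{eq:RSB} fails. Along a subsequence $R_{12}^2$ then tends in probability to a constant $q^2$, with $q\ge0$. We show by the cavity method~\cite{Talagrand} that $q=0$ implies $J\le J_c$, and that $q>0$ is impossible. In the limit $|v_a\cdot v_b|=q$ for all $a\neq b$, so the $v_a$ are equal up to sign and $|v_a|^2=q$. We fix a point $(Q,q)$ as in Eq.~\eqref{eq:good}, and put $C=Q-q$ and $K=K[C]$.

\medskip\noindent\emph{Frozen magnetization.}
Let $\bar\sigma$ be the time average of $\sigma$. The traces of the square and of the cube of $\av{\bar\sigma\bar\sigma^T}/N$ tend to $q^2$ and $q^3$. One eigenvalue thus tends to $q$, and the sum of the squares of the others tends to zero. Let $m$ be the top eigenvector, with $|m|^2=Nq$, and let $\varepsilon=\operatorname{sign}(m\cdot\bar\sigma)$. For $q=0$ take $m=0$ and $\varepsilon=1$. Then $m\cdot\bar\sigma/N-\varepsilon q\to0$, and with Eq.~\eqref{eq:static} we obtain
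\begin{equation}
\Big\|\int_0^\beta\av{(\sigma(\tau)-\varepsilon m)(\sigma(\tau)-\varepsilon m)^T}\,d\tau\Big\|_\op=o(N)
\label{eq:frozen}
\end{equation}
in probability. Let $s=m\cdot Wm/N$. Since $W$ is bounded, the limiting overlaps take the form
\begin{equation*}
Q^{ab}=\varepsilon_a\varepsilon_bq+\delta_{ab}C_a,\qquad P^{ab}[W]=\varepsilon_a\varepsilon_bs+\delta_{ab}U_a,
\end{equation*}
which defines the kernels $C_a$ and $U_a$.

Take $\kappa=0$ in Eq.~\eqref{eq:IBP}. The term containing the third replica becomes $-2\beta Jqs\,\varepsilon_a\varepsilon_b$, which is a function of the overlaps of the first two. As $\psi$ is arbitrary, the identity holds almost surely in the limit, without averages. For $\varepsilon_1=\varepsilon_2$ its $(1,1)$ and $(2,1)$ components read
\begin{equation*}
s+U_1=\alpha(q+C_1)+C_1D(s+U_1)+qDU_1,\qquad s=\alpha q+C_2Ds+qDU_1 .
\end{equation*}
Let $\mathcal A=\{\|Q^{11}-Q\|<\delta\}$, with $\delta$ chosen so that the boundary has zero limiting probability. Given a replica in $\mathcal A$, a second one falls in $\mathcal A$ with the same sign with positive probability. We subtract the two equations and solve, first for $U_1$ and then for $s$. Almost surely on $\mathcal A$,
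\begin{equation}
U_1=\alpha(\mathds 1-CD)^{-1}C+O(\delta),\qquad s=s_0+O(\delta),\qquad s_0=\frac{\alpha q}{(1-Jc)^2}.
\label{eq:s}
\end{equation}
In particular $\alpha D+DU_1D=K+O(\delta)$.

\medskip\noindent\emph{Cavity fields.}
Remove atom $i$, and mark the resulting system with a prime. The marginal law of the remaining paths is $\av{\cdot}'$ reweighted by $\Psi_1/\av{\Psi_1}'$, where for bounded $F$
\begin{equation*}
\Psi_F=\int\mu(d\sigma_i)\,F(\varepsilon\sigma_i)\exp\big[(\sigma_i,\xi)+\tfrac12W_{ii}(\sigma_i,D\sigma_i)\big],\qquad\xi=\sum_{j\ne i}W_{ij}D\sigma_j .
\end{equation*}
The symmetry of $\mu$ gives $\Psi_1\ge1$. As a function of the $i$th column of $G$, the field $\xi$ is Gaussian with bounded covariance, while $W_{ii}\to\alpha$. Hence $\av{\Psi_1}'$ is bounded in probability, and $\av{\cdot}'$ is at most this factor times the marginal law. Equations~\eqref{eq:frozen} and~\eqref{eq:s} therefore pass to the cavity system. Its own vector $m'$ is independent of column $i$ and equals $\pm m+o(\sqrt N)$. The same holds when two atoms are removed. Below, $\varepsilon$ refers to $m'$; the overall sign will not matter.

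Split $\xi=\varepsilon J\zeta_i+\tilde\xi$, where $\zeta_i=\sum_{j\ne i}W_{ij}m_j'$ is conditionally Gaussian with variance $s+o(1)$. By Eq.~\eqref{eq:frozen}, the covariance of $\tilde\xi$ with $\zeta_i$ tends to zero, and so does its covariance between different replicas. Within one replica its covariance is $DU_1D+o(1)$. Put
\begin{equation*}
\bar\Psi_F=\int\mu(d\sigma)\,F(\sigma)\exp\Big[J\zeta_i\int_0^\beta\sigma\,d\tau+\tfrac12\big(\sigma,(\alpha D+DU_1D)\sigma\big)\Big].
\end{equation*}
After replacing $W_{ii}$ by $\alpha$, the mean square of $\av{1_{\mathcal A}(\Psi_F-\bar\Psi_F)}'$ over column $i$ is a two-replica average of Gaussian exponential moments. These cancel when the cross covariances vanish, so the mean square tends to zero. Dividing by $\av{\Psi_1}'\ge1$ and using Eq.~\eqref{eq:s}, we find
\begin{equation}
\av{1_{\mathcal A}F(\varepsilon\sigma_i)}=\av{1_{\mathcal A}}\Big[\int F\,d\mu_{K,J\zeta_i}+O(\delta)\Big]+o(1).
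\label{eq:cavity}
\end{equation}
The last error tends to zero in mean, uniformly in $i$ by exchangeability.

The empirical law of the $|\zeta_i|$ approaches that of $\sqrt s\,|z|$. To see this, take an even bounded Lipschitz function $f$, and center each $f(\zeta_i)$ by its mean over column $i$. Up to $o(1)$, the centered variable for $i=2$ can be computed in the system without atom $1$. It then does not depend on column $1$, so it is uncorrelated with the centered variable for $i=1$. The average over $i$ thus tends to zero in mean square.

For some $p_\delta>0$, the event $\av{1_{\mathcal A}}\ge p_\delta$ has probability at least $p_\delta$. On it, Eq.~\eqref{eq:frozen} shows that the vector $\bar m=\av{1_{\mathcal A}\varepsilon\bar\sigma}/\av{1_{\mathcal A}}\in[-1,1]^N$ equals $\pm m+o(\sqrt N)$. Apply Eq.~\eqref{eq:cavity} with $F$ the time average. Up to errors that vanish as $N\to\infty$ and then $\delta\to0$, the vector $\bar m$ has energy and profile
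\begin{equation}
\bar m\cdot W\bar m/N=s_0,\qquad\rho(z)=m_K(yz),\qquad y=J\sqrt{s_0} .
\label{eq:profile}
\end{equation}
In particular $q(\rho)=q$. Taking instead $F=\sigma(\tau)\sigma(\tau')$ and averaging over $i$ gives $Q=\E\Gamma_{K,yz}+q(\rho)$. Hence
\begin{equation}
C=\E\Gamma_{K[C],yz}.
\label{eq:RS}
\end{equation}

If $q=0$, then $y=0$. The kernel $C\in\mathcal C$ then solves Eq.~\eqref{eq:sc}, so $J\le J_c$.

If $q>0$, Gaussian integration by parts and Eq.~\eqref{eq:RS} give $a(\rho)=y\,\E m_K'(yz)=yc$. Therefore
\begin{equation*}
\sqrt{e(\rho)}=\sqrt{\alpha q}+Jc\sqrt{s_0}=\sqrt{s_0}.
\end{equation*}
For small $\delta$, Eq.~\eqref{eq:profile} now contradicts the strict bound~\eqref{eq:strict}. A replica-symmetric glass would need an interaction energy that no vector with its magnetization profile can reach. This proves (iii).

\section{SK model in a transverse field}

Consider now
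\begin{equation}
H_{SK}=h\sum_i\sigma_i^z-\frac J2\sum_{i,j}W_{ij}\sigma_i^x\sigma_j^x,
\label{eq:HSK}
\end{equation}
where $W$ is symmetric, with independent centered Gaussian entries of variance $(1+\delta_{ij})/N$ for $i\le j$. Equation~\eqref{eq:Z} holds with this $W$ and $D=J\mathds 1$. We replace Eqs.~\eqref{eq:defs} and~\eqref{eq:e} by
\begin{equation*}
c_*=1/J,\qquad\Omega(C)=J^2\|C\|^2/4,\qquad K[C]=J^2C,\qquad e(\rho)=2a(\rho)\sqrt{q(\rho)} .
\end{equation*}
Then statements (i)--(iii) hold for $H_{SK}$, with Eq.~\eqref{eq:Jc} replaced by
\begin{equation}
\lim_{J\uparrow J_c}J\chi=1,\qquad\tfrac12h\coth\beta h\le J_c\le h\coth\beta h .
\label{eq:JcSK}
\end{equation}
The norm of $W$ tends to $2$, and Eq.~\eqref{eq:conc} is again Gaussian concentration. The model entered the proofs only through the following six computations.

\emph{Comparison.} Now $K[C]-K[\Cp]=J^2(C-\Cp)$, so $\theta(c)=Jc$. Also $1/c_*+k|_{c=c_*}=2J$. This gives Eqs.~\eqref{eq:comp} and~\eqref{eq:JcSK}.

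\emph{Stability.} Integration by parts in $W$ gives Eq.~\eqref{eq:IBP} for $\kappa<1/2$, with $P[\varphi]$ in place of $P[W\varphi]$ on the right side. The coefficient is $r_\kappa=\lim N^{-1}\kappa\Tr\varphi$, which tends to $1$ as $\kappa\uparrow1/2$ by the semicircle law. Thus $\gamma'=(r_\kappa+Jc)\gamma$. For $c>0$ we have $\gamma>0$ and $\gamma\ge\kappa\gamma'$, and hence $Jc\le1$.

\emph{Lower bound.} The action is itself Gaussian, with $\E S(\sigma^1)S(\sigma^2)=NJ^2\|Q^{12}\|^2/2$. We take $X=S$, without photons. The exponent in $\E\mathcal Y^2$ is then the first term on the right of Eq.~\eqref{eq:split}, with $\vartheta=J^2\chi^2<1$.

\emph{Energy of a profile.} With $q=|m|^2/N$, compare $m\cdot Wm/2+q\sqrt{N/2}\,z$ with $\sqrt q\,g'\cdot m$. The variances agree, and the first covariance exceeds the second by $N(q-m\cdot m'/N)^2/2$. The exponential moment of $\max m\cdot Wm/2$ therefore has rate at most $ta\sqrt q+\tfrac12t^2q(\Var V-q/2)+O(t^3)$. This proves Eq.~\eqref{eq:strict}.

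\emph{Upper bound and variational problem.} The determinant factor becomes $e^{NJ^2\|\mathbb Q\|^2/4}$, which is at most $e^{nN[\Omega(C)+O_n(\delta)]}$. On the face $c=c_*$ we have $Je-kq=J(2a\sqrt q-q)\le a^2/c_*$. In Eq.~\eqref{eq:EL}, $y=J\sqrt q$ and $w=Ja/\sqrt q-J^2c$. Hence Eq.~\eqref{eq:three} holds with $c'=c_*$.

\emph{Cavity fields.} At $\kappa=0$, the $(2,1)$ component of the integration by parts reads $s=qDC_1+C_2Dq$, so $s_0=2Jcq$. The term in $W_{ii}$ is a constant and drops out. The field $\tilde\xi$ has covariance $J^2C_1=K+O(\delta)$, and $\zeta_i$ has variance $q$. Equations~\eqref{eq:profile} and~\eqref{eq:RS} hold with $y=J\sqrt q$. Then $e(\rho)=2yc\sqrt q=s_0$, which again contradicts Eq.~\eqref{eq:strict} if $q>0$.

This proves the criterion of Refs.~\cite{BrayMoore,MillerHuse} for the model~\eqref{eq:HSK} at every positive temperature. Its explicit consequences already improve on the known regions. The overlap vanishes for $h>2J\tanh\beta h$, where Ref.~\cite{MWhigh} required the constant $4$, and Replica Symmetry is broken for all $h<J\tanh\beta h$.

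\section{Conclusions}

We have located the spin-glass transition of the multimode Dicke model with Gaussian couplings, keeping the quantum dynamics of both atoms and photons. Below $J_c$ the thermodynamics is that of one self-consistent atom. Above $J_c$ the modulus of the overlap fluctuates at every coupling. This establishes the RSB at intermediate fields suggested in Ref.~\cite{RTC}. The transverse-field SK model obeys the same three statements, with a different self-interaction kernel and a different marginal susceptibility.

Our results concern thermal equilibrium at positive temperature, without a longitudinal field or cavity losses. They do not give the free energy of the Dicke glass, or the shape of its overlap distribution beyond Eq.~\eqref{eq:RSB}. Whether the breaking is of the full Parisi type is a question that we leave open.

\end{document}
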